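\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Obs}[The]{Observation}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\Large\bf Primitives Modulo $m$ and the Hopf and Singer Conjectures for K\"ahler Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove the Singer conjecture, hence also the Hopf conjecture on the sign of the Euler characteristic, for every aspherical compact K\"ahler manifold whose fundamental group is residually finite and good in Serre's sense. It suffices, more generally, that the central extensions of this group by finite cyclic groups be sofic. Virtually locally indicable groups are treated as well. We also prove that every perverse sheaf on a projective algebraic $K(\pi,1)$ has non-negative Euler characteristic. The method comes from K\"ahler hyperbolicity, where the metric has a bounded primitive on a covering. We replace the bound by a congruence: a class that is exact modulo $m$ on an $N$-sheeted covering acts on its cohomology with rank $O(N/\log m)$, however large the primitive may be.}

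\section{Introduction}

In this paper, we apply a method from hyperbolicity theory to the K\"ahler case of two conjectures on closed aspherical manifolds $X$ of real dimension $2n$ (see [Luc02, Chapter 11]):

\vspace{1ex}

$(1)$\, the {\bf Hopf conjecture}, in Thurston's form: $(-1)^n\chi(X)\geq 0$;

\vspace{1ex}

$(2)$\, the {\bf Singer conjecture}: the universal cover $\widetilde X$ carries no non-zero $L^2$ harmonic form of degree $k\neq n$. In other words, the $L^2$ Betti numbers $b_k^{(2)}(X)$ vanish for $k\neq n$.

\vspace{1ex}

The second implies the first by Atiyah's index theorem [Ati76]. To our knowledge, both are open for K\"ahler manifolds of complex dimension $n\geq 3$.

\vspace{1ex}

We start from the mechanism behind Gromov's K\"ahler hyperbolicity [Gro91], which also appears in the partial $p$-K\"ahler hyperbolicity of Kasuya and Popovici [KP23]. One writes the $p$-th power of a metric as an exact form on $\widetilde X$, integrates by parts, and controls the remaining term by a bound on the primitive. In [KP23], this is required only of the part of the metric that lives on a subbundle of $T^{1,\,0}X$. On an aspherical manifold, exactness is automatic and the whole difficulty lies in the bound.

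We weaken the requirement in an arithmetic way. Primitives are taken to be integral cochains, and exactness is asked for only {\bf modulo an integer $m$}. Integration by parts then shows that a certain determinant is divisible by a high power of $m$. The primitive occurs in the proof of this divisibility but not in the determinant, so its size plays no role.

Our main result is the following (cf. $\S$\ref{section:universal}, where the group-theoretic terms are recalled).

\begin{The}\label{The:main} Let $(X,\,\omega)$ be a connected compact K\"ahler manifold with $\dim_\C X=n$ and let $\Gamma=\pi_1(X)$. Suppose that the lift of $\omega$ to $\widetilde X$ is exact, as it is when $X$ is aspherical. Suppose also that one of the following holds:

\vspace{1ex}

(a)\, $\Gamma$ is {\bf residually finite} and {\bf good};

(b)\, for arbitrarily large $m$, all the central extensions of $\Gamma$ by $\Z/m$ are {\bf sofic};

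(c)\, $\Gamma$ has a {\bf locally indicable} subgroup of finite index.

\vspace{1ex}

\noindent Then $b_k^{(2)}(X)=0$ for all $k\neq n$. Consequently,
\begin{equation}\label{eqn:signs}(-1)^n\chi(X)\geq 0 \hspace{3ex}\mbox{and}\hspace{3ex} (-1)^{n-q}\,\chi(X,\,\Omega^q_X)\geq 0, \hspace{3ex} q=0,\dots,n.\end{equation}
\end{The}

The inequalities (\ref{eqn:signs}) do not need residual finiteness. Recall that a complex variety is an {\it algebraic $K(\pi,1)$} if every cohomology class of positive degree with coefficients in a finite local system vanishes on some finite unramified covering. Aspherical projective manifolds with good fundamental group have this property. The next statement (cf. Theorems \ref{The:betti} and \ref{The:perverse}) proves, for all these varieties, the extension of the Hopf conjecture to perverse sheaves proposed in [LMW21] and [AW21].

\begin{The}\label{The:introd_perverse} Let $X$ be a complex projective variety, possibly singular, that is an {\bf algebraic $K(\pi,1)$} or has a finite morphism to a projective one. Then $$\chi(X,\,\Pc)\geq 0$$ for every {\bf perverse sheaf} $\Pc$ of $\C$-vector spaces on $X$. If $X$ is smooth, (\ref{eqn:signs}) holds.
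\end{The}

As in [KP23], one can impose the hypothesis on a power $\omega^p$ only. The conclusion is then partial: it holds in the degrees $k$ with $|k-n|\geq p$ (cf. Theorem \ref{The:betti} and Proposition \ref{Prop:indicable}). All the proofs follow the pattern

\vspace{2ex}

\hspace{2ex} $(\star)$\hspace{3ex} $\begin{array}{c}\omega^p \mbox{ has a suitable {\bf primitive} on a covering}\\ \Downarrow\\ \mbox{the cup product by } [\omega]^p \mbox{ has {\bf negligible rank}}\\ \Downarrow\\ \mbox{the cohomology is negligible in the degrees } k \mbox{ with } |k-n|\geq p,\end{array}$

\vspace{2ex}

\noindent in which the second arrow is the hard Lefschetz theorem. The first arrow rests on the estimate of $\S$\ref{section:estimate}, except in case (c), where we use formal series instead.

\vspace{1ex}

We do not prove the two conjectures for all aspherical K\"ahler manifolds. In particular, residual finiteness alone is not enough for our argument, because it need not pass to finite central extensions [Del78]. What Theorem \ref{The:main} says about the general case is that a K\"ahler counterexample would have, for every large $m$, a non-sofic central extension of its fundamental group by $\Z/m$.

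\vspace{2ex}

{\bf Relation to earlier work.} The previous results that we know of in arbitrary dimension are of two kinds.

\vspace{1ex}

$\bullet$\, The first kind bounds the primitive. Gromov [Gro91] proved the vanishing when $\omega$ has a bounded primitive on $\widetilde X$. Jost and Zuo [JZ00] and Cao and Xavier [CX01] allowed linear growth, which covers non-positive sectional curvature. The second arrow in $(\star)$ is Gromov's idea. Our hypotheses impose no growth or curvature condition.

\vspace{1ex}

$\bullet$\, The second kind uses the cotangent bundle or a linear representation of $\Gamma$. The inequality for perverse sheaves was obtained in [LMW21] when $\Omega^1_X$ is nef, in [AW21] from suitable rigid local systems, and by Deng and Wang [DW24] when $\Gamma$ is large and has an almost faithful linear representation. The Singer conjecture was proved in [DL24] for semismall Albanese maps and residually finite $\Gamma$. The inequalities for $\chi(X,\,\Omega_X^q)$ were conjectured in [AMW23]. We use no representation with infinite image. On the other hand, we do not recover the theorem of [DW24], since linear groups need not be good.

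\vspace{1ex}

Several tools are borrowed. Bounding the arithmetic of a chain complex by Hadamard's inequality goes back to Gabber (see [Sou99]). The passage from finite complexes to $\widetilde X$ is L\"uck's approximation argument [Luc94], in the sofic form of [ES05]. For abelian varieties, the hard Lefschetz theorem was combined with algebra over the group ring by Bhatt, Schnell and Scholze [BSS18].

\section{Primitives modulo $m$}\label{section:estimate}

This section is purely combinatorial.

\subsection{The rank of a cup product}

Let $X$ be a finite connected simplicial complex with totally ordered vertices.

\begin{Def} A {\bf complex over $X$} is a simplicial complex $Y$ with a simplicial map $Y\to X$ that is injective on each simplex. It has {\bf at most $N$ sheets} if at most $N$ simplices of $Y$ lie over each simplex of $X$.
\end{Def}

Coverings are examples, and others will appear in $\S$\ref{subsection:sofic}. The vertices of each simplex of $Y$ inherit an order. The cup product of cochains of degrees $j$ and $k$ is given by $$(a\cup x)(v_0,\dots,v_{j+k})=a(v_0,\dots,v_j)\,x(v_j,\dots,v_{j+k}).$$ Integration by parts takes the form of the Leibniz rule
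\begin{equation}\label{eqn:Leibniz}\delta(a\cup x)=\delta a\cup x+(-1)^j\,a\cup\delta x.\end{equation}

We write $\delta_k$ for the coboundary on $C^k(Y)$, and we denote a cochain on $X$ and its pullbacks by the same letter. For a cocycle $c$ of degree $d\geq 1$ on $X$ and an integer $k$, put
\begin{equation}\label{eqn:B}B:C^k(Y)\oplus C^{k+d-1}(Y)\longrightarrow C^{k+1}(Y)\oplus C^{k+d}(Y), \hspace{3ex} B(x,\,y)=(\delta x,\ c\cup x+\delta y).\end{equation}

\begin{Obs}\label{Obs:rank} If $Y$ is finite and the coefficients lie in a field, the rank of $c\,\cup:H^k(Y)\to H^{k+d}(Y)$ is
\begin{equation}\label{eqn:rho}\rho^k_Y(c)=\rk B-\rk\delta_k-\rk\delta_{k+d-1}.\end{equation}
\end{Obs}

\noindent {\it Proof.} The first projection maps $\im B$ onto $\im\delta_k$. Its kernel is $c\cup\ker\delta_k+\im\delta_{k+d-1}$. The quotient of this kernel by $\im\delta_{k+d-1}$ is the image of $c\,\cup$ in cohomology. \hfill $\Box$

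\subsection{The main estimate}

From now on, all ranks are taken in characteristic zero. An integral cocycle $c$ is said to be {\bf exact modulo $m$} on $Y$ if $c=\delta a+m\,c'$ for some integral cochains $a$ and $c'$ on $Y$.

\begin{The}\label{The:estimate} For every integral cocycle $c$ of degree $d\geq 1$ on $X$, there is a constant $C=C(X,\,c)$ with the following property. If $Y$ is a complex over $X$ with at most $N$ sheets and $c$ is exact modulo $m\geq 2$ on $Y$, then
\begin{equation}\label{eqn:estimate}\rho_Y^k(c)\leq\frac{C\,N}{\log m} \hspace{5ex}\mbox{for all } k.\end{equation}
\end{The}

\noindent {\it Proof.} View $B$ as an integral matrix in the bases given by the simplices. Put $r=\rk B$ and $r_0=\rk\delta_k+\rk\delta_{k+d-1}$, so that $\rho^k_Y(c)=r-r_0$. We may assume $r>0$. Let $\Delta$ be a non-zero $r\times r$ minor of $B$. We estimate $|\Delta|$ from both sides.

\vspace{1ex}

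$\bullet$ {\it Upper bound.} If $X$ has $s$ simplices, $B$ has at most $2sN$ rows. The non-zero entries of a row are at most $\dim X+1$ signs and at most one value of $c$. So every row has Euclidean norm at most $K:=(\dim X+1+\max|c|^2)^{1/2}$, and Hadamard's inequality gives
\begin{equation}\label{eqn:upper}|\Delta|\leq K^{2sN}.\end{equation}

$\bullet$ {\it Lower bound.} Write $c=\delta a+m\,c'$. By (\ref{eqn:Leibniz}), we have $B=B_0+m\,B_1$, where $$B_0(x,\,y)=\big(\delta x,\ (-1)^d\,a\cup\delta x+\delta(y+a\cup x)\big), \hspace{4ex} B_1(x,\,y)=(0,\ c'\cup x).$$ Both matrices are integral. The map $B_0$ factors through $(x,\,y)\mapsto(\delta x,\,\delta(y+a\cup x))$, whose image is $\im\delta_k\oplus\im\delta_{k+d-1}$. Hence $\rk B_0\leq r_0$.

Expand $\Delta$ by multilinearity in the columns. Any term with more than $r_0$ columns taken from $B_0$ vanishes. Every other term has at least $r-r_0$ columns taken from $m\,B_1$. Thus $m^{r-r_0}$ divides the non-zero integer $\Delta$, so
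\begin{equation}\label{eqn:lower}m^{r-r_0}\leq|\Delta|.\end{equation}

$\bullet$ Comparing (\ref{eqn:upper}) with (\ref{eqn:lower}) yields (\ref{eqn:estimate}) with $C=2s\log K$. \hfill $\Box$

\section{Finite coverings}\label{section:finite}

All coverings are unramified, and all manifolds and varieties are connected.

\subsection{Virtually divisible classes}

\begin{Def}\label{Def:divisible} An integral cohomology class on $X$ is {\bf virtually divisible} if, for arbitrarily large $m$, it is exact modulo $m$ on some finite covering of $X$. A real class is {\bf virtually divisible} if it is a real linear combination of such integral classes.
\end{Def}

This property is preserved by pullback under continuous maps. On an algebraic $K(\pi,1)$, every class of positive degree has it. Since finite morphisms preserve ampleness, every variety as in Theorem \ref{The:introd_perverse} carries an ample line bundle whose integral first Chern class is virtually divisible.

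\begin{The}\label{The:betti} Let $(X,\,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $1\leq p\leq n$. Suppose that $[\omega]^p$ is virtually divisible.

Then, for every $\varepsilon>0$, there is a finite covering $Y\to X$, of degree $N$ say, such that $$b_k(Y)\leq\varepsilon N \hspace{5ex}\mbox{whenever}\hspace{1ex} |k-n|\geq p.$$ If $p=1$, the inequalities (\ref{eqn:signs}) hold.
\end{The}

\noindent {\it Proof.} Triangulate $X$ and write $[\omega]^p=\sum_{j=1}^lt_j\,[c_j]$, where the $c_j$ are integral cocycles with virtually divisible classes. Fix $m\geq 2$. Passing to a common covering, we find $Y$ on which each $c_j$ is exact modulo some $m_j\geq m$.

By the hard Lefschetz theorem on $Y$, the cup product by $[\omega]^p$ is injective on $H^k(Y,\,\R)$ for $k\leq n-p$. For these $k$, Poincar\'e duality and Theorem \ref{The:estimate} give $$b_{2n-k}(Y)=b_k(Y)\leq\sum_{j=1}^l\rho_Y^k(c_j)\leq\frac{C'N}{\log m},$$ with $C'$ independent of $m$ and $Y$. This proves the first claim.

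Let $p=1$. Euler characteristics are multiplicative in finite coverings, and $h^{q,\,i}(Y)\leq b_{q+i}(Y)$. Therefore $$(-1)^{n-q}N\,\chi(X,\,\Omega_X^q)=\sum_{i=0}^n(-1)^{n-q-i}\,h^{q,\,i}(Y)\geq -n\,\varepsilon N.$$ Divide by $N$ and let $\varepsilon\to 0$. The sign of $\chi(X)=\sum_q(-1)^q\chi(X,\,\Omega_X^q)$ follows. \hfill $\Box$

\vspace{2ex}

Some hypothesis on $[\omega]$ is needed. The product of $\mathbb{P}^1$ and a curve of genus $\geq 2$ has a good fundamental group and a negative Euler characteristic. On this surface, $[\omega]^2$ is virtually divisible but $[\omega]$ is not.

\subsection{Perverse sheaves}\label{subsection:perverse}

We will use the hard Lefschetz theorem in the following form, conjectured by Kashiwara and proved by Mochizuki [Moc07]:

\vspace{1ex}

{\it If $L$ is an ample line bundle and $\Pc$ is a semisimple perverse sheaf of $\C$-vector spaces on a projective variety $Y$, then $c_1(L)^j:H^{-j}(Y,\,\Pc)\to H^j(Y,\,\Pc)$ is bijective for all $j\geq 0$.}

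\begin{The}\label{The:perverse} Let $X$ be a projective variety with an ample line bundle $L$ such that $c_1(L)\in H^2(X,\,\Z)$ is virtually divisible. Then $\chi(X,\,\Pc)\geq 0$ for every perverse sheaf $\Pc$ of $\C$-vector spaces on $X$.
\end{The}

\noindent {\it Proof.} $\bullet$ {\it A cochain model.} Triangulate $X$ compatibly with a stratification for which $\Pc$ is constructible. By [KS90, $\S$8.1], $\Pc$ is quasi-isomorphic to a bounded complex $\Fc$ of sheaves that have finite-dimensional stalks and are constant on the open simplices. Such an $\Fc$ amounts to complexes $F^\bullet_\sigma$, one for each simplex, with compatible chain maps $F^\bullet_\tau\to F^\bullet_\sigma$ for $\tau\subset\sigma$.

For a finite covering $f:Y\to X$, the open stars form an acyclic cover of $Y$. So $H^\bullet(Y,\,f^\star\Pc)$ is computed by the total \v{C}ech complex
\begin{equation}\label{eqn:Cech}C^k(Y,\,\Fc)=\bigoplus_{\sigma\subset Y,\ \dim\sigma+i=k}F^i_{f(\sigma)}.\end{equation}
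Simplicial cochains act on it by the cup product formula, in which the value of $x$ is carried from the face to the simplex by the structure map. The rule (\ref{eqn:Leibniz}) holds for the total differential.

\vspace{1ex}

$\bullet$ {\it Reduction to simple sheaves over $\Q$.} The matrices defining $\Fc$ have entries in a finitely generated $\Q$-algebra $R\subset\C$. Constructibility says that certain maps $F^\bullet_\tau\to F^\bullet_\sigma$ are quasi-isomorphisms. Perversity says that the stalks $F^\bullet_\sigma$ and the costalks, which are the complexes of compactly supported cochains of the open stars, are exact in certain degrees. These conditions depend only on the ranks of finitely many matrices over $R$.

Invert finitely many non-zero minors so as to fix these ranks, and divide by a maximal ideal. This gives a perverse sheaf over a number field. Its Euler characteristic is unchanged, because the dimensions in (\ref{eqn:Cech}) are. Restriction of scalars to $\Q$ multiplies it by the degree of the field. Since $\chi$ is additive, we may assume that $\Pc$ is a simple perverse sheaf over $\Q$, and we choose $\Fc$ over $\Q$ for this sheaf.

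A semisimple representation in characteristic zero stays semisimple under extension of scalars and restriction to a subgroup of finite index. Hence $f^\star\Pc\otimes\C$ is semisimple for every finite covering $f$.

\vspace{1ex}

$\bullet$ {\it The estimate.} Choose a basis in each $F^i_\sigma$. The images of these finitely many vectors under the structure maps, the differentials and their compositions form a finite set. They generate lattices in the $F^i_\sigma$ that are preserved by all these maps. Fix bases of the lattices.

The complex (\ref{eqn:Cech}) is now integral, and integral cochains act on it by integral matrices. Let $c$ be an integral cocycle representing $c_1(L)$ and form the matrix (\ref{eqn:B}) for this complex. If $f$ has degree $N$, this matrix has $O(N)$ rows, whose norms are bounded independently of $f$. These facts and (\ref{eqn:Leibniz}) are all that was used in proving Observation \ref{Obs:rank} and Theorem \ref{The:estimate}. So, when $c$ is exact modulo $m$ on $Y$, it acts on $H^\bullet(Y,\,f^\star\Pc)$ with rank at most $CN/\log m$, where $C$ depends only on $X$, $c$ and $\Fc$.

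\vspace{1ex}

$\bullet$ {\it Conclusion.} By the hard Lefschetz theorem, for $j\geq 1$ the map $c\,\cup$ is injective on $H^{-j}(Y,\,f^\star\Pc)$, and this space has the same dimension as $H^j(Y,\,f^\star\Pc)$. Thus $$N\,\chi(X,\,\Pc)=\chi(Y,\,f^\star\Pc)\geq-\sum_{j\neq 0}\dim H^j(Y,\,f^\star\Pc)\geq-\frac{2CN}{\log m}.$$ It remains to divide by $N$ and let $m\to+\infty$. \hfill $\Box$

\vspace{2ex}

Theorem \ref{The:introd_perverse} follows from Theorems \ref{The:betti} and \ref{The:perverse} and the remarks after Definition \ref{Def:divisible}. Applied to an intersection complex, it shows that the intersection cohomology of any irreducible subvariety $Z\subset X$ has an Euler characteristic that is zero or of sign $(-1)^{\dim Z}$.

\section{The universal cover}\label{section:universal}

\subsection{Reminder on $L^2$ cohomology and a rank criterion}\label{subsection:L2}

We refer to [Luc02, Chapter 1] for the von Neumann dimension $\dim_\Gamma$. Let $X$ be a finite connected complex and let $\Gamma=\pi_1(X)$. For a left $\C\Gamma$-module $M$, put $C^k(X,\,M)=\operatorname{Hom}_\Gamma(C_k(\widetilde X),\,M)$. Once a lift of each simplex is chosen, the operators $\delta_k$ and $B$ act on these spaces by matrices over $\C\Gamma$ that do not depend on $M$.

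Suppose that $M$ is a space of functions on $\Gamma$, with $(g\cdot u)(h)=u(g^{-1}h)$. Then $C^k(X,\,M)$ is identified with the space of cochains $x$ on $\widetilde X$ such that
\begin{equation}\label{eqn:M-cochains}\big(h\mapsto x(h^{-1}\sigma)\big)\in M \hspace{4ex}\mbox{for every $k$-simplex $\sigma$ of $\widetilde X$}.\end{equation}
For $M=\ell^2\Gamma$, these are the square-summable cochains. In this case we write $\rk_\Gamma$ for the $\Gamma$-dimension of the closure of the image of an operator, and we put $$\overline H^k=\ker\delta_k\big/\,\overline{\im\delta_{k-1}}, \hspace{4ex} b_k^{(2)}(X)=\dim_\Gamma\overline H^k.$$ By analogy with (\ref{eqn:rho}), we set $$\rho^k_\Gamma(c)=\rk_\Gamma B-\rk_\Gamma\delta_k-\rk_\Gamma\delta_{k+d-1}.$$

\begin{Lem}\label{Lem:criterion} Let $(X,\,\omega)$ be a smoothly triangulated compact K\"ahler manifold of dimension $n$. If $[\omega]^p=\sum_jt_j\,[c_j]$ for finitely many real cocycles $c_j$, then $$b^{(2)}_{2n-k}(X)=b_k^{(2)}(X)\leq\sum_j\rho_\Gamma^k(c_j), \hspace{5ex} k\leq n-p.$$
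\end{Lem}

\noindent {\it Proof.} Let $c$ be a cocycle of degree $d$. The first projection maps $\overline{\im B}$ to a dense subspace of $\overline{\im\delta_k}$. Its kernel contains the closure of $c\cup\ker\delta_k+\im\delta_{k+d-1}$. By the additivity of $\dim_\Gamma$, the map $c\,\cup:\overline H^k\to\overline H^{k+d}$ therefore has $\Gamma$-rank at most $\rho^k_\Gamma(c)$.

Let $\Hc^k$ be the space of $L^2$ harmonic $k$-forms on $\widetilde X$. By Dodziuk's theorem [Dod77], integration over simplices induces an isomorphism $\Hc^k\to\overline H^k$. This is the de Rham map of the local system $\ell^2\Gamma$, so it takes the exterior product by a closed form on $X$ to the cup product by its class.

Since $\omega$ is K\"ahler, $\omega^p\wedge\cdot$ maps $\Hc^k$ to $\Hc^{k+2p}$. It is pointwise injective for $k\leq n-p$. Hence $[\omega]^p\,\cup$ has $\Gamma$-rank $b_k^{(2)}(X)$ on $\overline H^k$, and the inequality follows from the subadditivity of the rank. The equality is given by the Hodge star operator. \hfill $\Box$

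\subsection{Sofic central extensions}\label{subsection:sofic}

A group $G$ is {\it sofic} if, for every finite $F\subset G$ and every $\varepsilon>0$, there are a non-empty finite set $S$ and permutations $s\mapsto s\cdot g$ of $S$, one for each $g\in G$, such that at least $(1-\varepsilon)|S|$ points $s$ satisfy
\begin{equation}\label{eqn:regular}s\cdot 1=s, \hspace{3ex} (s\cdot g)\cdot h=s\cdot(gh), \hspace{3ex} s\cdot g\neq s\cdot h \hspace{1ex}\mbox{if}\hspace{1ex} g\neq h,\end{equation}
for all $g,h\in F$. We call these points {\it regular}. Residually finite groups and amenable groups are sofic.

\begin{Prop}\label{Prop:sofic} Let $c$ be an integral $2$-cocycle on a finite connected complex $X$ and let $m\geq 2$. Suppose that the class of $c$ modulo $m$ is the pullback of the class in $H^2(\Gamma,\,\Z/m)$ of a central extension $$1\longrightarrow\Z/m\longrightarrow G\longrightarrow\Gamma\longrightarrow 1$$ with $G$ sofic. Then $\rho^k_\Gamma(c)\leq C/\log m$ for all $k$, where $C$ is the constant of Theorem \ref{The:estimate}.
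\end{Prop}

We first build finite complexes that take the place of finite coverings.

\begin{Lem}\label{Lem:models} Under this hypothesis, there are complexes $Y_i$ over $X$ and positive integers $N_i$ such that:

\vspace{1ex}

(i)\, $Y_i$ has at most $N_i$ sheets and exactly $N_i$ vertices over each vertex of $X$, and the map $Y_i\to X$ is injective on the neighbours of each vertex;

(ii)\, $c$ is exact modulo $m$ on $Y_i$;

(iii)\, for each $r$, the combinatorial ball of radius $r$ about all but $o(N_i)$ vertices of $Y_i$ is isomorphic over $X$ to a ball of radius $r$ in $\widetilde X$.
\end{Lem}

\noindent {\it Proof.} $\bullet$ {\it Notation.} Choose a lift $\tilde v\in\widetilde X$ of each vertex $v$. The lift of an edge $v<w$ that starts at $\tilde v$ ends at $\gamma_{vw}\tilde w$ for some $\gamma_{vw}\in\Gamma$. Thus the vertices of $\widetilde X$ are the pairs $(v,\,\gamma)$. Its simplices over $v_0<\dots<v_k$ are the families $(v_a,\,\gamma_a)_a$ with $\gamma_b=\gamma_a\gamma_{v_av_b}$ for $a<b$.

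Let $Z\subset G$ be the kernel, with generator $z$ corresponding to $1\in\Z/m$, and lift $\gamma_{vw}$ to $g_{vw}\in G$. On every triangle $u<v<w$ we have $$g_{uv}\,g_{vw}=g_{uw}\,z^{e(u,v,w)}.$$ The $\Z/m$-valued cocycle $e$ represents the pullback of the extension class, so it is cohomologous to $c$ modulo $m$.

Take finite sets $F_i$ increasing to $G$, each a union of $Z$-cosets containing $1$ and the $g_{vw}^{\pm1}$. Take $\varepsilon_i\to 0$, and let $S_i$ be as in the definition of soficity.

\vspace{1ex}

$\bullet$ {\it Construction.} A {\it block} is a set $s\cdot Z\subset S_i$ such that $s$ and all the points of $s\cdot Z$ are regular. By (\ref{eqn:regular}), $Z$ acts simply transitively on each block, and distinct blocks are disjoint. If $N_i$ is the number of blocks, then $mN_i/|S_i|\to 1$.

Let $O=s\cdot Z$ be a block and let $g\in F_i$ have image $\gamma\in\Gamma$. Since $Z$ is central, the image of $O$ under the permutation attached to $g$ is $$s\cdot(gZ)=(s\cdot g)\cdot Z.$$ This set depends only on $O$ and $\gamma$. We denote it by $O\gamma$. It need not be a block.

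The vertices of $Y_i$ are the pairs $(v,\,O)$ with $O$ a block. Its simplices over $v_0<\dots<v_k$ are the families of vertices $(v_a,\,O_a)_a$ with $O_b=O_a\gamma_{v_av_b}$ for all $a<b$. A simplex is determined by its image in $X$ and by $O_0$. Moreover, each map $O\mapsto O\gamma_{vw}$ is injective, being induced by a permutation. This proves (i).

\vspace{1ex}

$\bullet$ {\it Proof of (ii).} Choose a point $s_O$ in each block. On an edge from $(v,\,O)$ to $(w,\,O')$ with $v<w$, define $\alpha\in\Z/m$ by $s_O\cdot g_{vw}=s_{O'}\cdot z^\alpha$. Consider a triangle with vertices numbered $0,1,2$. Since all points of blocks are regular, we can compute $(s_0\cdot g_{01})\cdot g_{12}$ in two ways: \begin{eqnarray*}(s_0\cdot g_{01})\cdot g_{12} & = & (s_1\cdot z^{\alpha_{01}})\cdot g_{12}=(s_1\cdot g_{12})\cdot z^{\alpha_{01}}=s_2\cdot z^{\alpha_{12}+\alpha_{01}},\\ (s_0\cdot g_{01})\cdot g_{12} & = & s_0\cdot(g_{02}\,z^e)=(s_0\cdot g_{02})\cdot z^e=s_2\cdot z^{\alpha_{02}+e}.\end{eqnarray*} Hence $e=\delta\alpha$ on $Y_i$, so $c$ is exact modulo $m$ there.

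\vspace{1ex}

$\bullet$ {\it Proof of (iii).} Fix a finite set $E\subset\Gamma$ containing $1$, and let $\widehat E$ be its preimage in $G$. For large $i$, we have $\widehat E\widehat E\subset F_i$. For all but $o(|S_i|)$ points $s$, the point $s$ and all the points $s\cdot g$ with $g\in\widehat E\widehat E$ are regular.

For such an $s$, put $O=s\cdot Z$. By (\ref{eqn:regular}), the sets $O\gamma$ with $\gamma\in EE$ are pairwise distinct blocks, and $(O\gamma)\gamma'=O(\gamma\gamma')$ for $\gamma,\gamma'\in E$. Let $E$ consist of the products of at most $r+1$ elements $\gamma_{vw}^{\pm1}$. Then $(w,\,\gamma)\mapsto(w,\,O\gamma)$ embeds the ball of radius $r$ about $(v,\,1)$ in $Y_i$ as a full subcomplex. By (i), the vertices have no further neighbours than those coming from $\widetilde X$. So the image is the whole ball of radius $r$ about $(v,\,O)$. \hfill $\Box$

\vspace{2ex}

\noindent {\it Proof of Proposition \ref{Prop:sofic}.} Let $A$ be one of the operators $B$, $\delta_k$, $\delta_{k+d-1}$ on $\widetilde X$, and let $A_i$ be the corresponding operator on $Y_i$. We recall L\"uck's argument, which shows that
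\begin{equation}\label{eqn:approx}\lim_{i\to+\infty}\frac{\rk A_i}{N_i}=\rk_\Gamma A.\end{equation}

By (i), the matrices $A_i^\star A_i$ have size $O(N_i)$ and uniformly bounded norms. Let $\mu_i$ be the counting measure of their eigenvalues, divided by $N_i$. A diagonal entry of a fixed power of $A_i^\star A_i$ depends only on a ball of fixed radius. So, by (iii), the moments of $\mu_i$ converge to those of the spectral measure $\mu$ of $A^\star A$ with respect to the von Neumann trace. Hence $\mu_i\to\mu$ weakly.

The product of the non-zero eigenvalues of $A_i^\star A_i$ is a positive integer. Therefore $\mu_i((0,\,t])\leq C_1/|\log t|$ for $0<t<1$, with $C_1$ independent of $i$. It follows that $\mu_i((0,\,+\infty))\to\mu((0,\,+\infty))$, which is (\ref{eqn:approx}).

Now (\ref{eqn:rho}), (\ref{eqn:approx}), property (ii) and Theorem \ref{The:estimate} give $$\rho^k_\Gamma(c)=\lim_{i\to+\infty}\frac{\rho^k_{Y_i}(c)}{N_i}\leq\frac{C}{\log m}.$$ \hfill $\Box$

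\subsection{Locally indicable groups}

A group is {\it locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. Such a group $\Gamma$ has a Conradian left order. Fix one, and let $\C((\Gamma))$ be the space of functions on $\Gamma$ with well-ordered support. It is a left $\C\Gamma$-module. We use two published results.

\vspace{1ex}

(A)\, ([JL20])\, {\it The division closure $\Dc$ of $\C\Gamma$ in the algebra of operators affiliated with the von Neumann algebra of $\Gamma$ is a Hughes-free division ring. In particular, $\rk_\Gamma$ coincides with the rank over $\Dc$ on matrices over $\C\Gamma$.}

\vspace{1ex}

(B)\, ([Gra20, $\S$8])\, {\it If $\C\Gamma$ has a Hughes-free division ring of fractions, the action of $\C\Gamma$ on $\C((\Gamma))$ extends to this division ring.}

\vspace{1ex}

Membership in $\C((\Gamma))$ depends only on the support. So this module tolerates multiplication by a primitive of any size.

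\begin{Prop}\label{Prop:indicable} Let $(X,\,\omega)$ be a compact K\"ahler manifold of dimension $n$ whose fundamental group has a locally indicable subgroup of finite index, and let $1\leq p\leq n$. If the lift of $\omega^p$ to $\widetilde X$ is exact, then $b_k^{(2)}(X)=0$ whenever $|k-n|\geq p$.
\end{Prop}

\noindent {\it Proof.} The statement concerns only $\widetilde X$, so we may pass to a finite covering and assume $\Gamma$ locally indicable. Let $c$ be a real cocycle representing $[\omega]^p$, and write $c=\delta a$ on $\widetilde X$.

Put $M=\C((\Gamma))$ and let $x\in C^k(X,\,M)$ be a cocycle. If $a\cup x$ is non-zero on a simplex, then $x$ is non-zero on its last $k$-face. Since subsets of well-ordered sets are well-ordered, $a\cup x$ satisfies (\ref{eqn:M-cochains}). By (\ref{eqn:Leibniz}), $c\cup x=\delta(a\cup x)$. Thus $c$ acts by zero on $H^\bullet(X,\,M)$.

By (A) and (B), $M$ is a non-zero left vector space over $\Dc$. It therefore has $\Dc$ as a direct summand, and $c$ acts by zero on $H^\bullet(X,\,\Dc)$. The proof of Observation \ref{Obs:rank} applies to the complex $C^\bullet(X,\,\Dc)$ of finite-dimensional right $\Dc$-vector spaces. Together with (A), it gives $\rho^k_\Gamma(c)=0$ for all $k$. We conclude by Lemma \ref{Lem:criterion}. \hfill $\Box$

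\subsection{Proof of Theorem \ref{The:main}}

Case (c) of the vanishing is Proposition \ref{Prop:indicable} with $p=1$.

\vspace{1ex}

$\bullet$ {\it Hypothesis (a) implies hypothesis (b).} A group is {\it good} if it has the same cohomology as its profinite completion for all finite coefficient modules [Ser94, I.2.6]. Every class in $H^2(\Gamma,\,\Z/m)$ then vanishes on a subgroup $\Gamma'$ of finite index. The corresponding central extension contains $\Gamma'\times\Z/m$ with finite index. It is thus residually finite, hence sofic.

\vspace{1ex}

$\bullet$ {\it Vanishing under hypothesis (b).} The classes in $H^2(X,\,\R)$ that vanish on the image of $H_2(\widetilde X,\,\Z)$ form a rational subspace, which contains $[\omega]$. So $[\omega]=\sum_{j=1}^lt_j\,[c_j]$ with integral cocycles $c_j$ whose classes lie in this subspace. They need not be of type $(1,\,1)$.

Since $\widetilde X$ is simply connected, $H^2(\widetilde X,\,\Z)=\operatorname{Hom}(H_2(\widetilde X,\,\Z),\,\Z)$, and each $[c_j]$ lifts to zero in this group. Hopf's exact sequence $$0\longrightarrow H^2(\Gamma,\,\Z)\longrightarrow H^2(X,\,\Z)\longrightarrow H^2(\widetilde X,\,\Z)$$ shows that $[c_j]$ comes from $H^2(\Gamma,\,\Z)$. Its reduction modulo $m$ is therefore the pullback of the class of a central extension of $\Gamma$ by $\Z/m$.

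For every $m$ as in (b), Lemma \ref{Lem:criterion} and Proposition \ref{Prop:sofic} give $$b_k^{(2)}(X)\leq\frac{1}{\log m}\,\sum_{j=1}^lC(X,\,c_j), \hspace{5ex} k\neq n.$$ Letting $m\to+\infty$, we obtain $b_k^{(2)}(X)=0$ for $k\neq n$.

\vspace{1ex}

$\bullet$ {\it The signs.} Let $\Hc^{q,\,i}$ be the space of $L^2$ harmonic $(q,\,i)$-forms on $\widetilde X$. Atiyah's theorem [Ati76] gives $\chi(X,\,\Omega_X^q)=\sum_i(-1)^i\dim_\Gamma\Hc^{q,\,i}$ and $\chi(X)=\sum_k(-1)^k\,b_k^{(2)}(X)$. Only the terms of total degree $n$ survive, so $$(-1)^{n-q}\chi(X,\,\Omega^q_X)=\dim_\Gamma\Hc^{q,\,n-q}\geq 0 \hspace{3ex}\mbox{and}\hspace{3ex} (-1)^n\chi(X)=b_n^{(2)}(X)\geq 0.$$ \hfill $\Box$

\vspace{3ex}

\noindent {\bf References.}

\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[AMW23]\, D. Arapura, L. Maxim, B. Wang --- {\it Hodge-Theoretic Variants of the Hopf and Singer Conjectures} --- arXiv e-print (2023).

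[AW21]\, D. Arapura, B. Wang --- {\it Perverse Sheaves on Varieties with Large Fundamental Groups} --- arXiv e-print (2021).

[Ati76]\, M. F. Atiyah --- {\it Elliptic Operators, Discrete Groups and von Neumann Algebras} --- Ast\'erisque {\bf 32-33} (1976), 43-72.

[BSS18]\, B. Bhatt, C. Schnell, P. Scholze --- {\it Vanishing Theorems for Perverse Sheaves on Abelian Varieties, Revisited} --- Selecta Math. {\bf 24} (2018), 63-84.

[CX01]\, J. Cao, F. Xavier --- {\it K\"ahler Parabolicity and the Euler Number of Compact Manifolds of Non-Positive Sectional Curvature} --- Math. Ann. {\bf 319} (2001), 483-491.

[Del78]\, P. Deligne --- {\it Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques} --- C. R. Acad. Sci. Paris, S\'er. A, {\bf 287} (1978), 203-208.

[DL24]\, L. F. Di Cerbo, L. Lombardi --- {\it Singer Conjecture for Varieties with Semismall Albanese Map and Residually Finite Fundamental Group} --- Proc. Roy. Soc. Edinburgh Sect. A (2024).

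[Dod77]\, J. Dodziuk --- {\it De Rham-Hodge Theory for $L^2$-Cohomology of Infinite Coverings} --- Topology {\bf 16} (1977), 157-165.

[DW24]\, Y. Deng, B. Wang --- {\it Linear Chern-Hopf-Thurston Conjecture} --- arXiv e-print (2024).

[ES05]\, G. Elek, E. Szab\'o --- {\it Hyperlinearity, Essentially Free Actions and $L^2$-Invariants. The Sofic Property} --- Math. Ann. {\bf 332} (2005), 421-441.

[Gra20]\, J. Gr\"ater --- {\it Free Division Rings of Fractions of Crossed Products of Groups with Conradian Left-Orders} --- Forum Math. {\bf 32} (2020), 739-772.

[Gro91]\, M. Gromov --- {\it K\"ahler Hyperbolicity and $L^2$ Hodge Theory} --- J. Diff. Geom. {\bf 33} (1991), 263-292.

[JL20]\, A. Jaikin-Zapirain, D. L\'opez-\'Alvarez --- {\it The Strong Atiyah and L\"uck Approximation Conjectures for One-Relator Groups} --- Math. Ann. {\bf 376} (2020), 1741-1793.

[JZ00]\, J. Jost, K. Zuo --- {\it Vanishing Theorems for $L^2$-Cohomology on Infinite Coverings of Compact K\"ahler Manifolds and Applications in Algebraic Geometry} --- Comm. Anal. Geom. {\bf 8} (2000), 1-30.

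[KP23]\, H. Kasuya, D. Popovici --- {\it Partially Hyperbolic Compact Complex Manifolds} --- arXiv e-print (2023).

[KS90]\, M. Kashiwara, P. Schapira --- {\it Sheaves on Manifolds} --- Grundlehren Math. Wiss. {\bf 292}, Springer, 1990.

[LMW21]\, Y. Liu, L. Maxim, B. Wang --- {\it Aspherical Manifolds, Mellin Transformation and a Question of Bobadilla-Koll\'ar} --- J. Reine Angew. Math. {\bf 781} (2021), 1-18.

[Luc94]\, W. L\"uck --- {\it Approximating $L^2$-Invariants by Their Finite-Dimensional Analogues} --- Geom. Funct. Anal. {\bf 4} (1994), 455-481.

[Luc02]\, W. L\"uck --- {\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory} --- Ergeb. Math. Grenzgeb. (3) {\bf 44}, Springer, 2002.

[Moc07]\, T. Mochizuki --- {\it Asymptotic Behaviour of Tame Harmonic Bundles and an Application to Pure Twistor $D$-Modules, I and II} --- Mem. Amer. Math. Soc. {\bf 185} (2007).

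[Ser94]\, J.-P. Serre --- {\it Cohomologie galoisienne} --- 5th edition, Lecture Notes in Math. {\bf 5}, Springer, 1994.

[Sou99]\, C. Soul\'e --- {\it Perfect Forms and the Vandiver Conjecture} --- J. Reine Angew. Math. {\bf 517} (1999), 209-221.

\end{document}
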